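\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hk}{\mathrm{Hk}^{\mathrm{loc}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Taut}{\mathrm{Taut}}
\newcommand{\Gc}{\check G}
\newcommand{\Tc}{\check T}
\newcommand{\gc}{\check{\mathfrak g}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\uU}{\underline U}
\newcommand{\uV}{\underline V}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
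\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Tautological classes on shtukas and the trivial representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split semisimple group over a finite field. We prove that a cohomology class on a moduli stack of $G$-shtukas is tautological whenever it has the Hecke eigenvalues of the trivial representation, as expected by Feng--Yun--Zhang. With the legs fixed, the converse holds too, and we determine all relations among tautological classes. The analogous expectation for the generalized eigenspace holds below an explicit degree and fails in that degree. We use the geometric Langlands equivalence in positive characteristic, and inherit its mild restriction on the characteristic.
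\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Chern classes of automorphic vector bundles on a Shimura variety are invariant under Hecke correspondences. In the compact case, Matsushima's formula identifies the invariant cohomology with the cohomology of the compact dual. In the noncompact case some of these classes vanish, and Eisenstein series contribute new ones. Van der Geer \cite{vdG} found the relations among the Chern classes for the moduli space of abelian varieties. Franke \cite{Fr} described the whole summand of the cohomology of congruence subgroups that belongs to the trivial representation.

Feng--Yun--Zhang \cite{FYZ} introduced the corresponding \emph{tautological classes} on the stack $\Sht_G^\mu$ of shtukas with $r$ minuscule legs on a curve $X$. They construct a \emph{phantom tautological ring} $C^\mu_G$, which is free over $H^*(X^r)$ with fiber $\bigotimes_iH^*(G/P_{\mu_i})$, and a homomorphism
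\begin{equation}\label{eq:FYZ}
C_G^\mu\longrightarrow H^*(\Sht^\mu_G)
\end{equation}
whose image is the tautological ring. This map has a kernel because $\Sht_G^\mu$ is not proper. In \cite[\S1.4]{FYZ} they state the expectation that its image accounts for the Hecke eigenspace, or generalized eigenspace, of the trivial representation.

By \cite{AGKRRV1,AGKRRV3,GR}, the cohomology of shtukas can be expressed through coherent sheaves on the stack of Langlands parameters. When there are no legs, its nontempered part is analyzed in \cite{GLR}. These results do not say where the tautological classes lie, or which of them vanish.

In this article we decide both forms of the expectation, for every split semisimple group and arbitrary modification types. It is true for the eigenspace and false for the generalized eigenspace. We also compute the tautological ring of every fiber of $\Sht^\mu_G\to X^r$.

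\subsection{Main result}

Let $X$ be a smooth projective geometrically connected curve over $\FF_q$, and let $G\neq1$ be a split semisimple group over $\FF_q$. Cohomology is geometric, with coefficients in $k=\overline{\mathbb Q}_\ell$. We impose on $p=\operatorname{char}\FF_q$ the conditions of \cite[\S0.1]{GR}. For a given root datum they exclude finitely many primes.

Let $\Gc\supset\Tc$ be the dual group and its torus, with simple roots $\Delta$. For $\nu=\sum_{\alpha\in\Delta} n_\alpha\alpha$, put $\hgt\nu=\sum n_\alpha$ and $\supp\nu=\{\alpha:n_\alpha\ne0\}$. We write $\nu\ge0$ if every $n_\alpha$ is a nonnegative integer.

Fix dominant coweights $\mu=(\mu_1,\dots,\mu_r)$ of $G$ whose sum $|\mu|$ lies in $\mathbb Z\Delta$. Let $\Sht^\mu_G\to X^r$ be the stack of iterated shtukas whose $i$-th modification is bounded by $\mu_i$. Its relative dimension is $d=2\hgt|\mu|$. Put
\[
V=V_{\mu_1}\otimes\dots\otimes V_{\mu_r}\in\Rep(\Gc),
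\]
and write $V(\nu)$ for its $\nu$-weight space. We normalize intersection cohomology to begin in degree $0$. For minuscule $\mu_i$ it is ordinary cohomology.

\begin{defn}[Tautological classes]
The space $\Taut^*\subset IH^*(\Sht^\mu_G)$ is the $H^*(X^r)$-span of the products $\prod_i\ev_i^*\phi_i$. Here $\ev_i$ is the map to the local Hecke stack that records the $i$-th modification, and $\phi_i$ is an intersection cohomology class on the substack bounded by $\mu_i$.
\end{defn}

For minuscule $\mu_i$, this is the image of \eqref{eq:FYZ}.

\subsubsection{The Hecke eigenspace}

The spherical Hecke algebra $\TT=\bigotimes_v\TT_v$ acts on $IH^*(\Sht_G^\mu)$ and on the intersection cohomology of each fiber. Where a leg meets $v$, we use V.~Lafforgue's extension of the Hecke operators, recalled in \S\ref{sec:coh}. Let $\fm\subset\TT$ be the maximal ideal of the trivial representation, generated by the elements $T-\deg T$. For a $\TT$-module $M$, write $M[\fm^n]$ for the part killed by $\fm^n$, and put $M[\fm^\infty]=\bigcup_nM[\fm^n]$.

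\begin{thm}\label{thm:main}
We have
\[
IH^*(\Sht^\mu_G)[\fm]\ \subset\ \Taut^*\ \subset\ IH^*(\Sht^\mu_G)[\fm^{r+1}].
\]
\end{thm}

\subsubsection{The tautological ring of a fiber}

Geometric Satake identifies $V^*$ with $\bigotimes_iIH^*(\Gr_{\le\mu_i})$, and places $V(\nu)^*$ in degree $d-2\hgt\nu$.

\begin{thm}\label{thm:fiber}
Let $y$ be a geometric point of $X^r$. Pullback from the local Hecke stacks factors through a map
\[
V^*\longrightarrow IH^*(\Sht^\mu_{G,y}).
\]
Its image is $IH^*(\Sht^\mu_{G,y})[\fm]$, and its kernel is $\bigoplus_{\nu\not\ge0}V(\nu)^*$.
\end{thm}

Suppose that the $\mu_i$ are minuscule. Then each weight line $V_{\mu_i}(\nu_i)^*\subset H^*(G/P_{\mu_i})$ is spanned by a Schubert class $\sigma_{\nu_i}$. The theorem says that on a fiber
\[
\ev_1^*\sigma_{\nu_1}\cdots\ev_r^*\sigma_{\nu_r}\neq0\iff\nu_1+\dots+\nu_r\ge0,
\]
and that the nonzero products form a basis of the eigenspace.

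\subsubsection{The generalized eigenspace}

Since $V(0)\ne0$, we may define
\[
c_\mu=d-2\max\{\hgt\nu:\ V(\nu)\ne0,\ \nu\ge0,\ \supp\nu\ne\Delta\}.
\]

\begin{thm}\label{thm:gen}
There is an isomorphism of graded vector spaces
\[
IH^*(\Sht^\mu_G)[\fm^\infty]\cong H^*(X^r)\otimes\bigoplus_{\nu\ge0}V(\nu)^*\otimes k[z_\alpha:\alpha\notin\supp\nu],\qquad\deg z_\alpha=0.
\]
Moreover:
\begin{enumerate}
\item For $i<c_\mu$ we have $IH^i(\Sht^\mu_G)[\fm^\infty]=\Taut^i$. In the minuscule case, \eqref{eq:FYZ} is injective in these degrees.
\item The space $IH^{c_\mu}(\Sht^\mu_G)[\fm^\infty]$ is infinite-dimensional, so it is strictly larger than $\Taut^{c_\mu}$.
\end{enumerate}
\end{thm}

Table \ref{tab} gives examples for $G=\mathrm{PGL}_n$. There the $\varpi_j$ are the fundamental coweights, $h_i$ is the hyperplane class at the $i$-th leg, and $0\le a_i<n$. The ring in the last row is the monomial parking function algebra of \cite{PS}.

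\begin{table}[htbp]
\centering
\caption{Tautological rings of fibers}\label{tab}
\begin{tabular}{ccccc}
\hline
$G$ & $\mu$ & $\prod h_i^{a_i}\ne0$ if and only if & dimension & $c_\mu$\\
\hline
$\mathrm{PGL}_2$ & $2m$ copies of $\varpi_1$ & $\sum a_i\le m$ & $\sum_{j\le m}\binom{2m}{j}$ & $2m$\\
$\mathrm{PGL}_n$ & $(\varpi_1,\varpi_{n-1})$ & $a_1+a_2<n$ & $n(n+1)/2$ & $2$\\
$\mathrm{PGL}_n$ & $n$ copies of $\varpi_1$ & $\#\{i:a_i<j\}\ge j$ for all $j\le n$ & $(n+1)^{n-1}$ & $2n-2$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
Level structures away from $y$ define finite \'etale covers, so the relations in Theorem \ref{thm:fiber} are the same at every level. Over the geometric generic point, a class in the tower that is invariant under the adelic group descends to level one and is killed by $\fm$. Hence the invariant classes in the tower are exactly the tautological ones.
\end{remark}

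\begin{remark}
We do not determine the kernel of \eqref{eq:FYZ} on the total space in degrees $i\ge c_\mu$.
\end{remark}

\subsection{Strategy}

In \S\ref{sec:taut} we pair compactly supported cohomology with tautological classes. This gives a map $\pi$ from the cohomology of a fiber to $V$. We also show that exchanging a moving leg with a fixed one alters a tautological class only along their collision divisor. This yields the second inclusion in Theorem \ref{thm:main}.

In \S\ref{sec:spectral} we compute the stack of Langlands parameters near the parameter of the trivial representation. The result is a Koszul presentation of the completed cohomology of shtukas.

The two descriptions are compared in \S\ref{sec:proof}. Partial Frobenius forces $\pi$ to be a scalar on each weight space, and the determinant line bundle shows that the scalars are nonzero. This proves Theorems \ref{thm:fiber} and \ref{thm:gen}. For Theorem \ref{thm:main} we add one fixed leg of very large type. Every eigenclass extends to the larger stack, where it lies in the range in which the whole generalized eigenspace is tautological.

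Three of the techniques have precedents. Treating all modification types together by a Tannakian argument goes back to Drinfeld and to \cite{La,LZ}. Commutators supported on a collision divisor appear in \cite{LW}. Local operators are combined with a dimension count from geometric Langlands in \cite[\S3]{Wa}, to prove an Atiyah--Bott formula for geometric periods.

\subsection{Notations}\label{sec:not}

Stacks over $\FF_q$ are base changed to $\overline{\FF}_q$. We fix $q^{1/2}\in k$ and omit Tate twists from the notation. Let $\Gr$ be the affine Grassmannian, and let $\Hk=(L^+G\rtimes\operatorname{Aut}D)\backslash\Gr$ be the local Hecke stack, where $D$ is the pointed formal disc. We write $H^*(B\operatorname{Aut}D)=k[\hbar]$.

For $U\in\Rep(\Gc)$, let $\cS_U$ be its Satake sheaf, perverse and pure of weight zero on $\Gr$. Let $\cS_U^\vee$ be the Verdier dual on $\Gr$. Then $H^*(\Gr,\cS_U)=U$ and $H^*(\Gr,\cS_U^\vee)=U^*$. The degree $j$ part of $U$ is $U^j=\bigoplus_{2\hgt\nu=j}U(\nu)$. Put $U_{\ge0}=\bigoplus_{\nu\ge0}U(\nu)$. We use the following standard facts \cite[\S5]{Zhu}.
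\begin{itemize}
\item $H^*(\Hk,\cS_U^\vee)$ is free over $H^*(BG)[\hbar]$, with fiber $U^*$. A \emph{lift} of $\phi\in U^*$ is a homogeneous preimage $\widetilde\phi$.
\item The $L^+G$-equivariant cohomology of a convolution is spanned by products of classes from the two factors. These products induce the tensor structure on the fiber functor.
\item The Chern class of the determinant line bundle acts on $U$ as a principal nilpotent $e=\sum_{\alpha\in\Delta}e_\alpha$, with $0\ne e_\alpha\in\gc_\alpha$. This is due to Ginzburg \cite{Gi}; see also \cite[\S5]{YZ}.
\end{itemize}

Let $g_0\in\Tc$ be the element that acts on every $U^j$ by $q^{j/2}$. Its centralizer is $\Tc$. The Satake parameter of the trivial representation at $v$ is $g_0^{\deg v}$.

\section{Tautological classes}\label{sec:taut}

This section contains the geometric part of the argument. It holds in every characteristic.

\subsection{Cohomology of shtukas}\label{sec:coh}

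Let $I$ be an ordered finite set. The stack $l:\Sht_I\to X^I$ classifies legs $(x_i)$ and chains of modifications
\[
\cE_0\dashrightarrow\cE_1\dashrightarrow\cdots\dashrightarrow\cE_{|I|}\cong\Frob^*\cE_0.
\]
For a tuple $\uU=(U_i)_{i\in I}$ in $\Rep(\Gc)$, put
\[
U=\bigotimes_iU_i,\qquad \cS_{\uU}=\bigotimes_i\ev_i^*\cS_{U_i},\qquad \cS^\vee_{\uU}=\bigotimes_i\ev_i^*\cS^\vee_{U_i},\qquad\cH_{\uU}=l_!\cS_{\uU}.
\]
By the local model theorem \cite{Va}, $\cS_{\uU}$ is universally locally acyclic over $X^I$, with relative dual $\cS^\vee_{\uU}$. The cohomology sheaves $\cH^j_{\uU}$ are ind-lisse \cite{Xue}. So an identity between morphisms of such sheaves can be checked at one point.

A \emph{base} is a product $B=\prod_iB_i\subset X^I$, where each $B_i$ is either $X$ (a \emph{moving} leg) or a closed point (a \emph{fixed} leg). Write $H^n_c(B,\uU)=H^n(B,\cH_{\uU})$. Duality gives
\begin{equation}\label{eq:dual}
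H^{2\dim B-n}(\Sht_I|_B,\cS^\vee_{\uU})=H_c^n(B,\uU)^*.
\end{equation}
Tautological classes on the left are the $H^*(B)$-linear combinations of \emph{product classes} $\prod_i\ev_i^*\phi_i$, with $\phi_i\in H^*(\Hk,\cS^\vee_{U_i})$. For $\uV=(V_{\mu_i})$, we have $IH^i(\Sht_G^\mu)=H_c^{d+2r-i}(X^r,\uV)^*$.

We recall three structures from \cite[\S\S3--6]{La}.
\begin{enumerate}
\item \emph{Fusion.} The complex $\cH_{\uU}$ does not depend on the order of the legs, and restricting to a diagonal tensors the corresponding representations. Both isomorphisms come by proper base change from the Beilinson--Drinfeld local Hecke stacks.
\item \emph{Partial Frobenius.} The map $\mathrm{Fr}:(\cE_0,\dots,\cE_{|I|})\mapsto(\cE_1,\dots,\cE_{|I|},\Frob^*\cE_1)$, followed by a reordering of the legs, induces an isomorphism $F_1:(\Frob_X\times\mathrm{id})^*\cH_{\uU}\to\cH_{\uU}$.
\item \emph{Hecke operators.} Let $T\in\TT_v$ correspond to $E\in\Rep(\Gc)$. To apply $T$ to $\cH_{\uU}$, create two auxiliary legs $E,E^*$ at a point over $v$, apply $F_1^{\deg v}$ to the first, and annihilate the pair. Over $(X-v)^I$ this is the action of the usual finite \'etale Hecke correspondence.
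\end{enumerate}
We let $\TT$ act on \eqref{eq:dual} by transposition.

\begin{remark}\label{rem:fixed}
Suppose that a leg is fixed at a point $z$ not over $v$. The auxiliary legs in (3) move past it through isomorphisms of stacks. Hence (3) makes sense with any complex on $\Hk$ at that leg, and is functorial in the complex.

For example, take $f\in H^*(BG)$. Multiplication by the characteristic class $f(\cE_0|_z)$ comes from an endomorphism of the unit sheaf at an extra leg fixed at $z$. The class is independent of $z$, since $X$ is connected. So multiplication by it commutes with $\TT$.
\end{remark}

\subsection{The tautological map}

Take homogeneous $\phi_i\in U_i^*$ of total degree $-j$, and choose lifts. By relative duality, $\prod_i\ev_i^*\widetilde\phi_i$ is a morphism $\cH_{\uU}\to k_{X^I}[-j]$. Letting the $\phi_i$ run through bases, we obtain maps of sheaves
\[
\pi:\cH^j_{\uU}\longrightarrow U^j\otimes k_{X^I}.
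\]

\begin{lemma}\label{lem:pi}
The map $\pi$ has the following properties.
\begin{enumerate}
\item It is independent of the lifts, natural in $\uU$, and compatible with fusion.
\item It vanishes on $\fm\cH^j_{\uU}$.
\item For one leg, its image in $U$ is stable under $e$.
\item For two legs with irreducible $U_1,U_2$, it intertwines $F_1$ with $\pm g_0\otimes1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work on a closed fiber, where $\hbar$ pulls back to zero. Let $f\in H^{2m}(BG)$ with $m>0$. The class $f(\cE_i|_z)$ is independent of $z$. Taking $z$ away from the legs shows that it is independent of $i$. Since $\cE_{|I|}\cong\Frob^*\cE_0$ and Frobenius multiplies $f$ by $q^m$, the class equals $q^m$ times itself, and so is zero. Thus $\pi$ is independent of the lifts. Naturality follows, and compatibility with fusion is the description of the tensor structure in \S\ref{sec:not}.

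(2) Over $(X-v)^I$, the two projections from a Hecke correspondence at $v$ have the same composite with each $\ev_i$. So $T\in\TT_v$ multiplies product classes by $\deg T$ there.

(3) Multiplying a lift by the equivariant Chern class of the determinant line bundle gives another lift. Hence, on a fiber, $\pi$ intertwines cup product by this class with $e$.

(4) We check this at a point where the legs are distinct before and after applying $\mathrm{Fr}$, so that their order is immaterial. We have $\ev_2\circ\mathrm{Fr}=\ev_2$ and $\ev_1\circ\mathrm{Fr}=\Frob\circ\ev_1$. On fibers, $\mathrm{Fr}$ is a base change of the relative Frobenius of the bundle of Schubert varieties that parametrizes $\cE_0$ given $\cE_1$. Its degree is therefore $q^{d_1}$, where $d_1$ is their dimension. This cancels the factors $q^{-d_1/2}$ in the normalizations of $\cS_{U_1}$ and $\cS^\vee_{U_1}$, so $\mathrm{Fr}^*$ respects the duality pairing. Finally, Frobenius acts on $H^*(\Gr,\cS_{U_1})$ by $\pm g_0$.
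\end{proof}

\subsection{Hecke operators on tautological classes}

Let $\xi_i\in H^2(B)$ be the point class of the $i$-th moving leg.

\begin{lemma}\label{lem:swap}
Exchange a moving leg $i$ with an adjacent leg fixed at $z$. Then a product class goes to the same product, with the sign of the commutativity constraint, plus $\xi_i$ times a tautological class.
\end{lemma}

\begin{proof}
By the projection formula, it suffices to work on the two-leg Beilinson--Drinfeld local Hecke stack over $X\times\{z\}$. The two orders give two classes in the cohomology of the fusion sheaf, and they agree over $X-z$. The sheaf is universally locally acyclic over $X$, so their difference is the Gysin image of a class on the fiber at $z$. That fiber computes the equivariant cohomology of a convolution, which is spanned by restrictions of product classes. Restriction followed by the Gysin map is multiplication by $\xi_i$.
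\end{proof}

\begin{prop}\label{prop:unip}
Let $B$ have $r$ moving legs. Let $\fm'\subset\fm$ be generated by the $T-\deg T$ at the places that carry no fixed leg. Then $(\fm')^{r+1}$ kills every tautological class.
\end{prop}

\begin{proof}
The algebra generated by $H^*(B)$ and the classes $f(\cE_0|_z)$ commutes with $\TT$, by Remark \ref{rem:fixed}. The ideal $\mathfrak n$ generated in it by the $\xi_i$ satisfies $\mathfrak n^{r+1}=0$. So it suffices to show that
\[
T\eta\equiv\deg(T)\,\eta\pmod{\mathfrak n\cdot\Taut}
\]
for every product class $\eta$ and every $T$ at a place without fixed legs.

We follow $\eta$ through the transposes of the steps that define $T$. We claim that at each intermediate stage the class has the form
\[
\eta\cdot\kappa+\sum_i\xi_i\eta_i,
\]
where $\kappa$ is a sum of products of classes from the two auxiliary legs, and the $\eta_i$ are tautological for the enlarged set of legs. Indeed:
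\begin{itemize}
\item The first step multiplies $\eta$ by a class on the convolution stack of the auxiliary legs.
\item The map $\mathrm{Fr}$ changes only the factor belonging to the first auxiliary leg.
\item Exchanging that leg with the other auxiliary leg changes only their two factors.
\item Exchanging it with an original fixed leg preserves product classes.
\item Exchanging it with a moving leg is governed by Lemma \ref{lem:swap}.
\end{itemize}
The signs from passing all the original legs cancel, because their total parity is even whenever the stack is nonempty.

The last step turns the factors from the auxiliary legs into classes $f(\cE_0|_z)$. For $\kappa$ this class has degree zero, so it is a scalar. The scalar is computed without reference to the original legs. When there are none, it is the eigenvalue of $T$ on the constant function, which is $\deg T$.
\end{proof}

\section{The parameter of the trivial representation}\label{sec:spectral}

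In this section we compute the $\fm$-adic completion of $H_c^*(B,\uU)$. The result is Proposition \ref{prop:koszul}.

\subsection{Spectral description of the cohomology}

Let $\cY$ be the derived stack of Weil $\Gc$-local systems on $X$ \cite[\S24]{AGKRRV1}. It is the quotient by $\Gc$ of an affine derived scheme almost of finite type over $k$. In particular, $\Gamma(\cY,-)$ is exact. The tangent complex at $\sigma$ is the fiber of $\Frob-1$ acting on $R\Gamma(X,\gc_\sigma)[1]$. Let $\omega$ be the dualizing complex of $\cY$, and let $\mathcal L_U$ be the universal Weil local system on $\cY\times X$ attached to $U$.

\begin{thm}[{\cite{AGKRRV1,AGKRRV3,GR}}]\label{thm:input}
There are an open and closed substack $\cY'\subset\cY$ and isomorphisms of complexes on $X^I$
\[
\cH_{\uU}\cong R\Gamma\Big(\cY',\ \omega\otimes\mathop{\boxtimes}_{i\in I}\mathcal L_{U_i}\Big).
\]
They are natural in $\uU$, and compatible with fusion and partial Frobenius. In particular, the Hecke operator at $v$ attached to $E$ acts by the function $\sigma\mapsto\operatorname{tr}(\Frob_v,E_\sigma)$.
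\end{thm}

\begin{remark}
This is the only place where the assumption on $p$ is used. The statement is assembled as follows. By \cite[Main Theorem 0.3.10 and \S4]{AGKRRV3}, $\cH_{\uU}$ is the trace of a Hecke functor composed with Frobenius on $\mathrm{Shv}_{\mathrm{Nilp}}(\mathrm{Bun}_G)$. By \cite[\S0.1]{GR}, this category is $\mathrm{IndCoh}_{\mathrm{Nilp}}$ of a union of components of the stack of local systems with restricted variation. The corresponding trace on all of $\mathrm{IndCoh}$ is the right-hand side \cite[\S24]{AGKRRV1}.

The equality of the traces on $\mathrm{IndCoh}_{\mathrm{Nilp}}$ and on $\mathrm{IndCoh}$ is due to Beraldo--Lin--Reeves, and is quoted in \cite[\S\S0.2, 1.5]{GR}. We indicate why the Hecke functor does not affect it. The subcategory is where the homogeneous generators of $\Sym(\gc[-2])^{\Gc}$, acting at a point of $X$, are locally nilpotent \cite{AG}. These operators commute with Hecke functors. Summing them over the Frobenius orbit of the point defines the same subcategory, and makes each an eigenvector of Frobenius with eigenvalue $q^m\neq1$. An operator and its Frobenius conjugate act identically on a twisted trace, so these operators act on it by zero. The localizations in the \v Cech complex comparing the two traces therefore vanish.
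\end{remark}

\subsection{A local model}

Let $\sigma_0\in\cY(k)$ be the geometrically trivial local system on which geometric Frobenius acts by $g_0$.

\begin{lemma}\label{lem:point}
The zero locus of $\fm$ in $\cY$ is the single point $\sigma_0$, and $\sigma_0\in\cY'$. The zero locus is unchanged if finitely many places are omitted from $\fm$.
\end{lemma}

\begin{proof}
Let $\sigma$ lie in the zero locus, and let $E$ be irreducible. By Chebotarev's theorem, $E_\sigma$ and $E_{\sigma_0}$ have the same semisimplification. So $E_\sigma$ is geometrically unipotent, and all its Frobenius weights have the same parity. Let $E_1\subset E_2$ be the first two steps of its geometric socle filtration. The extension class gives a Frobenius-equivariant injection
\[
E_2/E_1\hookrightarrow H^1(X)\otimes E_1.
\]
The weights on the two sides have opposite parity. Hence $E_2=E_1$, and $\sigma$ is geometrically trivial.

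The Frobenius of $\sigma$ has the same characters as $g_0$. Since $g_0$ is regular semisimple, the two are conjugate. Finally, the constant function defines a nonzero functional on $\cH_\varnothing/\fm$, so $\sigma_0\in\cY'$.
\end{proof}

For $\alpha\in\Delta$, put $t_\alpha(g)=q\,\alpha(g)^{-1}-1$. These are local coordinates on $\Tc$ at $g_0$.

\begin{lemma}\label{lem:model}
There are an affine open neighborhood $\Spec R^\circ\subset\Tc$ of $g_0$ and an \'etale map $(\Spec A)/\Tc\to\cY$ which is an isomorphism over every infinitesimal neighborhood of $\sigma_0$, where
\[
A=R^\circ[\epsilon_\alpha,\zeta_\alpha]_{\alpha\in\Delta},\qquad \deg\epsilon_\alpha=-1,\quad\deg\zeta_\alpha=-2,\quad d\zeta_\alpha=t_\alpha\epsilon_\alpha.
\]
Both $\epsilon_\alpha$ and $\zeta_\alpha$ have weight $\alpha$. Over $g\in\Spec R^\circ$, the universal local system is geometrically trivial with Frobenius $g$. We have $\fm R^\circ=(t_\alpha)_{\alpha\in\Delta}$, even if finitely many places are omitted from $\fm$.
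\end{lemma}

\begin{proof}
The geometrically trivial local systems define a closed immersion $\Gc/\Gc\to\cY$. Its normal complex at $g$ is the fiber of $\Frob\otimes\operatorname{Ad}g-1$ on $(\tau^{\ge1}R\Gamma(X,k)\otimes\gc)[1]$. The eigenvalues of $\operatorname{Ad}g_0$ lie in $q^{\mathbb Z}$, and $H^1(X)$ has weight one. So near $g_0$ only $H^2(X)$ contributes, and the normal complex is
\[
\gc\xrightarrow{\ q\operatorname{Ad}g-1\ }\gc\qquad\text{in degrees }1,2.
\]
In particular the classical conormal sheaf vanishes. Hence, near $g_0$, the immersion is open on classical truncations.

The map $\Tc/\Tc\to\Gc/\Gc$ is \'etale and preserves stabilizers near $g_0$. Shrink the neighborhood so that it contains no other conjugate of $g_0$ and no other common zero of the $t_\alpha$. \'Etale maps lift uniquely to derived thickenings, so we obtain a map $(\Spec A)/\Tc\to\cY$ as required, with $H^0(A)=R^\circ$.

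It remains to identify $A$. After further shrinking, $q\operatorname{Ad}g-1$ is invertible except on the root spaces $\gc_{-\alpha}$ with $\alpha\in\Delta$, where it is $t_\alpha$. Thus the conormal complex is
\[
L=\bigoplus_{\alpha\in\Delta}[R^\circ\zeta_\alpha\xrightarrow{t_\alpha}R^\circ\epsilon_\alpha].
\]
Since $R^\circ$ is smooth, $A\to R^\circ$ has an equivariant section. Let $A_+$ be the augmentation ideal. It lies in degrees $\le-1$, so the fiber of $A_+\to L$ lies in degrees $\le-2$. As $L$ consists of free modules in degrees $-2$ and $-1$, this map splits equivariantly. The resulting map $\Sym_{R^\circ}L\to A$ is an isomorphism on $H^0$ and on cotangent complexes, hence an equivalence.

For the last assertion, use Lemma \ref{lem:point} and the fact that, for any place $v$, the map $\Tc\to\Gc/\!/\Gc$ given by $g\mapsto g^{\deg v}$ is \'etale at $g_0$.
\end{proof}

The stack $(\Spec R^\circ)/\Tc$ has trivial dualizing complex. Therefore $\omega$ pulls back to
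\begin{equation}\label{eq:omega}
\operatorname{Hom}_{R^\circ}(A,R^\circ)=R^\circ[\theta_\alpha,u_\alpha]_{\alpha\in\Delta},\qquad d=\sum_\alpha t_\alpha u_\alpha\frac{\partial}{\partial\theta_\alpha}.
\end{equation}
Here $\deg\theta_\alpha=1$ and $\deg u_\alpha=2$, both have weight $-\alpha$, and $\epsilon_\alpha$ acts as $\partial/\partial\theta_\alpha$. This is the Koszul complex of the regular sequence $(t_\alpha u_\alpha)$. Writing $u^\nu=\prod u_\alpha^{n_\alpha}$, we find
\begin{equation}\label{eq:Homega}
H^*(\omega)=\bigoplus_{\nu\ge0}R^\circ/(t_\alpha:\alpha\in\supp\nu)\cdot u^\nu.
\end{equation}

\subsection{A Koszul presentation}

A hat denotes $\fm$-adic completion in each degree. Put $R=k[\![t_\alpha:\alpha\in\Delta]\!]$.

\begin{prop}\label{prop:koszul}
The following statements hold, and are unaffected by omitting finitely many places from $\fm$.
\begin{enumerate}
\item There are isomorphisms $s:\cH^j_{\uU}/\fm\xrightarrow{\sim}U^j_{\ge0}\otimes k_{X^I}$, natural in $\uU$ and compatible with fusion. They intertwine $F_1$ with the action of $g_0$ on $U_1$.
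\item For any base $B$,
\[
\widehat H_c^*(B,\uU)\cong\left(\frac{H^*(B)\otimes U\otimes R[u_\alpha:\alpha\in\Delta]}{\sum_\alpha\operatorname{im}(t_\alpha u_\alpha+\Phi_\alpha)}\right)^{\Tc}.
\]
Here $\Phi_\alpha$ is an $R$-linear endomorphism of $H^*(B)\otimes\bigotimes_{i\text{ moving}}U_i\otimes R$. It has weight $-\alpha$, raises the degree in $H^*(B)$ by two, and does not depend on the fixed legs.
\item The completed Leray spectral sequence over $B$ degenerates. Its filtration is the increasing filtration by degree in the $u_\alpha$, with associated graded
\[
H^*(B)\otimes\bigoplus_{\nu\ge0}U(\nu)\otimes R/(t_\alpha:\alpha\in\supp\nu)\cdot u^\nu.
\]
Modulo $\fm$, this identification is the one induced by $s$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm:input}, each group in question is $\Gamma(\cY',\mathcal F)$ for a coherent sheaf $\mathcal F$. Exactness gives $\Gamma(\cY',\mathcal F)/\fm^n=\Gamma(\cY',\mathcal F/\fm^n)$. By Lemmas \ref{lem:point} and \ref{lem:model}, we may therefore compute completions by pulling back to $\Spec A$, tensoring with $R$ over $R^\circ$, and taking $\Tc$-invariants. This operation is exact.

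(1) The universal local system is flat over $A$, and it is geometrically constant over $R^\circ$. So the $j$-th cohomology sheaf of $\omega\otimes\boxtimes_i\mathcal L_{U_i}$ is the constant sheaf $H^j(\omega)\otimes U$, and $F_1$ acts on it through $g$ on $U_1$. By \eqref{eq:Homega}, the invariants modulo $\fm$ are $\bigoplus_{\nu\ge0}U(\nu)u^\nu$.

(2) The perfect $A$-module $R\Gamma(X,\mathcal L_{U_i})$ becomes $H^*(X)\otimes U_i\otimes R^\circ$ after base change to $R^\circ$. Lifting generators in degrees $2,1,0$ successively gives an equivariant model
\[
(H^*(X)\otimes U_i\otimes A,\ d+\delta),
\]
where $\delta$ has coefficients in $A^{<0}$. For degree reasons, $\delta=\sum_\alpha\Phi_{i,\alpha}\epsilon_\alpha$, where $\Phi_{i,\alpha}$ maps $H^0(X)\otimes U_i\otimes R^\circ$ to $H^2(X)\otimes U_i\otimes R^\circ$ and vanishes on the other summands. A fixed leg contributes the free module $U_i\otimes A$.

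Put $\Phi_\alpha=\sum_{i\text{ moving}}\Phi_{i,\alpha}$. These operators commute, since any two terms at the same leg have product zero. By the K\"unneth formula and \eqref{eq:omega}, we must compute the Koszul complex of the operators $t_\alpha u_\alpha+\Phi_\alpha$ on $H^*(B)\otimes U\otimes R[u]$. Filter it by the degree in $H^*(B)$. The associated graded is the Koszul complex of the regular sequence $(t_\alpha u_\alpha)$. So the cohomology is the stated cokernel, and it has the associated graded given in (3).

(3) The Leray filtration is obtained by replacing $\omega$ with $\tau^{\le j}\omega$. Every element of the $E_2$-page is represented by a sum of terms involving no $\theta_\alpha$, and such terms are cocycles. Hence the spectral sequence degenerates, and its $j$-th step is spanned by the terms containing $u^\nu$ with $2\hgt\nu\le j$.
\end{proof}

\section{Hecke eigenclasses}\label{sec:proof}

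We now compare the maps $\pi$ and $s$, and deduce the three theorems.

\subsection{Fibers}

\begin{prop}\label{prop:scalar}
There are scalars $a_\nu\in k^\times$, indexed by $\nu\ge0$, such that for every $\uU$ the map $\pi\circ s^{-1}:U_{\ge0}\to U$ is multiplication by $a_\nu$ on $U(\nu)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:pi}(2), $\pi\circ s^{-1}$ is a well-defined map of constant sheaves. By fusion it depends only on $U=\bigotimes_i U_i$. Extend it by zero on the remaining weight spaces to an endomorphism $a_U$ of $U$. It is natural in $U$, so there is a linear functional $a$ on $\mathcal O(\Gc)$ such that
\[
\langle\phi,a_Uv\rangle=a\big(g\mapsto\langle\phi,gv\rangle\big)\qquad(v\in U,\ \phi\in U^*).
\]

Let $U_1,U_2$ be irreducible. By Lemma \ref{lem:pi}(4) and Proposition \ref{prop:koszul}(1), $a_{U_1\otimes U_2}$ intertwines $g_0\otimes1$ with $\pm g_0\otimes1$. Comparing absolute values of eigenvalues, we see that it preserves each $U_1^j\otimes U_2$. So it commutes with $g_0\otimes1$.

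In terms of $a$, this says that $a(ff')=0$ whenever $f$ is a matrix coefficient of $g\mapsto gg_0-g_0g$ on $U_1$ and $f'$ is a matrix coefficient of $U_2$. These products span the ideal of the centralizer of $g_0$, which is $\Tc$. Thus $a$ factors through $\mathcal O(\Tc)$. In other words, $a_U$ acts on $U(\nu)$ by a scalar $a_\nu$ independent of $U$.

The image of $\pi$ is therefore $\bigoplus_{a_\nu\ne0}U(\nu)$. For trivial $U$, the map $\pi$ is the pairing with the constant function, so $a_0\ne0$. Suppose that $a_\nu\ne0$, and let $\alpha\in\Delta$. Choose $U$ and $v\in U(\nu)$ with $e_\alpha v\ne0$. By Lemma \ref{lem:pi}(3), $ev$ lies in the image of $\pi$. Its component of weight $\nu+\alpha$ is $e_\alpha v$, so $a_{\nu+\alpha}\ne0$. Induction on the height completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
The factorization through $V^*$ is Lemma \ref{lem:pi}(1), and the resulting map is the transpose of the stalk $\pi_y$. By Proposition \ref{prop:scalar}, $\pi_y$ identifies $\cH^*_{\uV,y}/\fm$ with the subspace $V_{\ge0}\subset V$. The dual of $\cH^*_{\uV,y}/\fm$ is $IH^*(\Sht^\mu_{G,y})[\fm]$, and the theorem follows.
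\end{proof}

\subsection{The generalized eigenspace}

Let $B$ be a base with $r$ moving legs. For each $i$, choose a basis of $U_i^*$ dual to a weight basis of $U_i$, and choose arbitrary lifts of its elements.

\begin{prop}\label{prop:range}
Let $n$ be an integer. Suppose that every weight $\nu\ge0$ of $U$ with $2\hgt\nu\ge n-2r$ has support $\Delta$. Then every element of $H^n_c(B,\uU)^*[\fm^\infty]$ is an $H^*(B)$-linear combination of products of the chosen lifts.
\end{prop}

\begin{proof}
By Proposition \ref{prop:koszul}(3) and the hypothesis, $\widehat H^n_c(B,\uU)$ is finite-dimensional, with graded pieces $H^{n-j}(B)\otimes U^j_{\ge0}$. Its dual is the space in question.

Consider the classes $\gamma\cdot\prod_i\ev_i^*\widetilde\phi_i$. Here $\bigotimes_i\phi_i$ runs through the basis elements dual to $U^j_{\ge0}$, and $\gamma$ runs through a basis of $H^{2r-n+j}(B)$. By Proposition \ref{prop:unip}, these classes are functionals on $\widehat H^n_c(B,\uU)$. Such a class vanishes on the $(j-1)$-st step of the Leray filtration. On the $j$-th graded piece, it is the tensor product of the Poincar\'e pairing against $\gamma$ with $(\bigotimes_i\phi_i)\circ\pi$. So the pairing matrix is block triangular, and its diagonal blocks are invertible by Proposition \ref{prop:scalar}. Hence the classes form a basis.
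\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
The space $IH^i(\Sht^\mu_G)[\fm^\infty]$ is the continuous dual of $\widehat H_c^{d+2r-i}(X^r,\uV)$. Continuous duality is exact on finite $R$-modules, so the displayed isomorphism follows from Proposition \ref{prop:koszul}(3). It implies (2), because $\Taut^*$ is finite-dimensional in each degree.

The hypothesis of Proposition \ref{prop:range} for $n=d+2r-i$ is exactly $i<c_\mu$. Together with Proposition \ref{prop:unip}, this gives the equality in (1).

For the injectivity, recall that $C_G^\mu\cong H^*(X^r)\otimes V^*$ as a graded vector space \cite[\S8]{FYZ}. By comparing dimensions, it suffices to show that $d-2\hgt\nu\ge c_\mu$ for each weight $\nu\not\ge0$ of $V$. Write $\nu=\nu^+-\nu^-$, where $\nu^\pm\ge0$ have disjoint supports. For a Weyl-invariant inner product we have $(\nu,\nu^-)<0$. So $(\nu,\alpha)<0$ for some $\alpha\in\supp\nu^-$, and $\nu+\alpha$ is again a weight. Repeating this shows that $\nu^+$ is a weight. Its support is not all of $\Delta$, and $\hgt\nu^+\ge\hgt\nu$, as required.
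\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The second inclusion is Proposition \ref{prop:unip}. We prove the first.

Let $\lambda$ be $N$ times the sum of the positive roots of $\Gc$, where $N>\hgt|\mu|+r$. Put $W=V_\lambda$ and $m=2\hgt\lambda$. Fix a closed point $x\in X$, and let $B=X^r\times\{x\}$.

\smallskip\noindent\emph{Step 1: adding a leg.}
Let $\mathbf 1$ be the trivial representation. There is a morphism
\[
\jmath:\cS_{\mathbf 1}\longrightarrow\cS_W[m]
\]
on $\Hk$ whose effect on cohomology sends $1$ to a highest weight vector $w\in W$. To see this, let $o\in\Gr_{\le\lambda}$ be the base point. The map $H^m(o^!\cS_W)\to H^m(\Gr,\cS_W)$ is nonzero, since it is dual to restriction to $o$ in the lowest degree. Classes in $H^m(o^!\cS_W)$ lift to equivariant cohomology by parity vanishing. Such a lift is the desired $\jmath$.

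Applying $\jmath$ at the last leg gives a morphism of complexes on $B$, and hence maps
\[
J:H^n_c(X^r,\uV)=H_c^n(B,(\uV,\mathbf 1))\longrightarrow H_c^{n+m}(B,(\uV,W)).
\]
By Remark \ref{rem:fixed}, $J$ commutes with the Hecke operators away from $x$. By Proposition \ref{prop:koszul}, it therefore passes to completions and to quotients by $\fm$.

\smallskip\noindent\emph{Step 2: $J$ is injective modulo $\fm$.}
Let $Q$ be the quotient of $H^*(X^r)\otimes V$ by the images of the operators $\Phi_\alpha\bmod\fm$. It is a representation of $\Tc$. Modulo $\fm$, the relations in Proposition \ref{prop:koszul}(2) no longer involve the $u_\alpha$. So $J$ becomes a map
\[
\bigoplus_{\nu\ge0}Q(\nu)\,u^\nu\longrightarrow\bigoplus_{\nu\ge0}(Q\otimes W)(\nu)\,u^\nu.
\]
It respects the filtrations by degree in $u$, up to the shift by $m$, since these are induced by the Leray filtrations.

The associated graded map is induced by the effect of $\jmath$ on the sheaves $\cH^j/\fm$. Under $\pi$, that effect is $v\mapsto v\otimes w$, by the construction of $\pi$ and Lemma \ref{lem:pi}(1). By Proposition \ref{prop:scalar}, the associated graded map is therefore
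\[
b\,u^\nu\longmapsto\frac{a_\nu}{a_{\nu+\lambda}}\,(b\otimes w)\,u^{\nu+\lambda},\qquad b\in Q(\nu).
\]
This is injective, so $J$ is injective modulo $\fm$.

\smallskip\noindent\emph{Step 3: conclusion.}
Let $0\ne\eta\in IH^*(\Sht^\mu_G)[\fm]$ be homogeneous. It is a functional on $H_c^n(X^r,\uV)/\fm$ for some $n\ge0$. By Step 2, $\eta=J^*\widetilde\eta$ for some $\widetilde\eta\in H_c^{n+m}(B,(\uV,W))^*[\fm]$.

Let $\nu$ be a weight of $V\otimes W$ with $2\hgt\nu\ge n+m-2r$. Then $|\mu|+\lambda-\nu\ge0$, and its height is at most $\hgt|\mu|+r<N$. Every coefficient of $|\mu|+\lambda$ is at least $N$, so $\supp\nu=\Delta$. Proposition \ref{prop:range} now expresses $\widetilde\eta$ as an $H^*(X^r)$-linear combination of products of lifts, for any choice of lifts.

We choose the lifts at the last leg as follows. Let $\psi_0,\psi_1,\dots$ be the basis of $W^*$, with $\psi_0$ dual to $w$. Pullback along $\jmath$ is an $H^*(BG)[\hbar]$-linear map $H^*(\Hk,\cS_W^\vee)\to H^*(BG)[\hbar]$. It sends $\widetilde\psi_0$ to $1$, and sends $\widetilde\psi_a$ to an element of positive degree for $a>0$. Replacing $\widetilde\psi_a$ by $\widetilde\psi_a-(\jmath^*\widetilde\psi_a)\widetilde\psi_0$, we may assume that $\jmath^*\widetilde\psi_a=0$ for $a>0$.

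With this choice, $J^*$ sends each product of lifts either to zero or to the product of its first $r$ factors. Hence $\eta=J^*\widetilde\eta$ is tautological.
\end{proof}

\end{document}
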